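\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\NL}{\mathsf{NL}}
\newcommand{\FNL}{\mathsf{FNL}}
\newcommand{\NC}{\mathsf{NC}}
\newcommand{\F}{\mathbb F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\tor}[1]{\langle #1\rangle}

\title{P\'olya's Problem is in $\mathsf{NC}$\\ and Even Directed Cycle is $\mathsf{NL}$-Complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
P\'olya's problem asks whether the entries of a given $0$--$1$ matrix can be signed so that its determinant equals its permanent. Equivalently, it asks whether a bipartite graph is Pfaffian. In 1989, Vazirani and Yannakakis showed that it is polynomial time equivalent to detecting an even cycle in a digraph. Robertson, Seymour, and Thomas, and independently McCuaig, solved both problems in polynomial time by recursive decomposition. In 2026, Pant and Singh gave a randomized algorithm for Pfaffian recognition in general graphs.

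In this paper, we determine the exact complexity of the even directed cycle problem: it is $\NL$-complete. So is Pfaffian recognition for a bipartite graph given with a perfect matching. Together with the recent parallel algorithm for bipartite matching, this puts P\'olya's problem in deterministic $\NC$. We extend the $\NC$ algorithm to nonbipartite classes that include all solid bricks and all graphs with a bounded odd cycle transversal. For these graphs we also construct a Pfaffian orientation and count perfect matchings in $\NC$, whenever such an orientation exists. We do not settle the case of general graphs.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

Counting perfect matchings is $\#\mathsf P$-complete, even in bipartite graphs~\cite{Valiant}. Pfaffian orientations identify graphs for which the count is a determinant computation. All graphs and digraphs in this paper are finite and simple, and a digraph may have cycles of length two.

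An orientation of a graph $G$ is \emph{Pfaffian} if all perfect matchings have the same sign in the Pfaffian of its skew-adjacency matrix. The graph is \emph{Pfaffian} if it has such an orientation. In particular, a graph without a perfect matching is Pfaffian. A subgraph $H$ is \emph{conformal} if $G-V(H)$ has a perfect matching. An orientation is Pfaffian if and only if every conformal even cycle is \emph{oddly oriented}, meaning that an odd number of its edges agree with either direction of traversal~\cite[Theorem~8.3.2]{LP}. Conformal subgraphs and spanning subgraphs of Pfaffian graphs are Pfaffian.

For a bipartite graph with colour classes of equal size, an orientation amounts to a \emph{signing} of the biadjacency matrix. The orientation is Pfaffian exactly when all nonzero terms in the expansion of the determinant have the same sign. Thus bipartite Pfaffian recognition is the problem that P\'olya raised in 1913~\cite{Polya}.

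In 1963, Kasteleyn proved that planar graphs are Pfaffian~\cite{Kasteleyn}. In 1975, Little characterized the Pfaffian bipartite graphs by excluding conformal even subdivisions of $K_{3,3}$~\cite{Little}. In 1989, Vazirani and Yannakakis proved that P\'olya's problem is polynomial time equivalent to deciding whether a digraph has a directed cycle of even length~\cite{VY}. Robertson, Seymour, and Thomas~\cite{RST}, and independently McCuaig~\cite{McCuaig}, then found a structure theorem that gives polynomial time algorithms for both.

Less is known for nonbipartite graphs. Fischer and Little characterized the Pfaffian near-bipartite graphs~\cite{FL}, and Miranda and Lucchesi gave a polynomial time algorithm for a class containing them~\cite{ML}. Carvalho, Lucchesi, and Murty extended Little's theorem to solid graphs~\cite{CLM12}. Recently, Pant and Singh placed general Pfaffian recognition in $\mathsf{coRP}$, by an identity test in characteristic two~\cite{PS}. Related algebraic methods find shortest even directed cycles~\cite{BHK,Chen}.

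Determinants can be computed in $\NC$, that is, in polylogarithmic time with polynomially many processors. It is therefore natural to ask whether the whole Pfaffian method, including recognition and the construction of the orientation, can be carried out in $\NC$. Vazirani did this for graphs with no $K_{3,3}$ minor~\cite{Vazirani}. For all bipartite graphs, however, the structural algorithms are recursive and the algebraic ones are randomized. To our knowledge, no deterministic $\NC$ algorithm was known for P\'olya's problem or for the even cycle problem. We prove a sharper statement for the latter.

\begin{theorem}\label{thm:even}
Deciding whether a digraph has an even directed cycle is $\NL$-complete.
\end{theorem}

Recall that $\NL$ is nondeterministic logarithmic space, that directed reachability is complete for it, and that $\NL\subseteq\NC^2$. So detecting an even cycle is exactly as hard as detecting a path. This is not obtained by guessing the cycle: a logarithmic space machine can follow a closed walk, but an even closed walk may consist of two odd cycles.

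We write $\FNL$ for the functions computable in logarithmic space with an $\NL$ oracle. Since $\NL$ is closed under complementation~\cite{Immerman,Szelepcsenyi}, this class is closed under composition, and its decision problems are those of $\NL$.

\begin{theorem}\label{thm:bipartite}
Given a bipartite graph $G$ together with a perfect matching, it is $\NL$-complete to decide whether $G$ is Pfaffian, and $\NL$-complete to decide whether a given orientation is Pfaffian. If $G$ is Pfaffian, a Pfaffian orientation can be constructed in $\FNL$. Consequently, P\'olya's problem is in $\NC$.
\end{theorem}

The last assertion uses the theorem of Chatterjee, Ghosh, Gurjar, Raj, and Thierauf that a perfect matching of a bipartite graph can be found, or shown not to exist, in $\NC$~\cite{CGGRT}; see also~\cite{KS}. Some matching algorithm is unavoidable here, because the disjoint union of $G$ and $K_{3,3}$ is Pfaffian if and only if $G$ has no perfect matching.

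The proof of Theorem~\ref{thm:bipartite} rests on the structure theorem of~\cite{RST,McCuaig}, which we use as a black box. The published algorithms split a graph repeatedly, first along tight cuts and then along certain cuts of four vertices. The recursion can have linear depth, tight cuts can cross, and each split changes the graph. We replace both recursions by direct descriptions of their final pieces. For tight cuts, three rounds suffice: one of dominators, one of dominators in the reversed digraph, and one of strong components. For the cuts of four vertices, we show that in a Pfaffian graph every cut that will ever be needed is already present at the start. Each final piece is then determined by any five of its vertices, and it remains to test the pieces for planarity.

We also treat nonbipartite graphs. An \emph{odd cover} of $G$ is a spanning subgraph whose components are single edges and odd cycles, with at least one odd cycle. Let $\cG_k$ be the class of graphs having a set $X$ of at most $k$ vertices such that, in every odd cover, some odd cycle meets $X$. This class contains every graph that becomes bipartite after deleting $k$ vertices, so $\cG_2$ contains the near-bipartite graphs. The class $\cG_0$ contains every graph whose perfect matching polytope is defined by the degree and nonnegativity constraints. By~\cite{CLM04}, these include all solid bricks.

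\begin{theorem}\label{thm:nonbipartite}
For every fixed $k$, there is an $\NC$ algorithm that decides whether a graph $G\in\cG_k$ is Pfaffian. If it is, the algorithm constructs a Pfaffian orientation and counts the perfect matchings of $G$. Testing a given orientation of $G$ is also in $\NC$.
\end{theorem}

The algorithm is given neither the set $X$ nor a perfect matching. It reduces the problem to polynomially many instances of Theorem~\ref{thm:bipartite} and one linear system over $\F_2$.

The rest of the paper is organized as follows. Section~\ref{sec:weightings} translates the problem into digraphs and reduces questions about orientations to graph recognition. Section~\ref{sec:reduction} reduces recognition to braces, and Section~\ref{sec:braces} recognizes Pfaffian braces in logarithmic space. Section~\ref{sec:parallel} proves the three theorems.

\section{Odd weightings of digraphs}
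\label{sec:weightings}

In this section, we show that orientations can be tested and constructed in $\FNL$ once the graph is known to be Pfaffian.

\subsection{From signings to weightings}

Let $G$ be bipartite with a perfect matching $M=\{a_1b_1,\ldots,a_nb_n\}$. The digraph $D(G,M)$ has vertices $1,\ldots,n$, and an arc $ij$ for every edge $a_ib_j$ with $i\ne j$. Every digraph arises in this way. A \emph{weighting} of a digraph is a map $w$ from its arcs to $\F_2$. It is \emph{odd} if every directed cycle has total weight $1$. A digraph with an odd weighting is called \emph{noneven}. The following correspondence is standard~\cite{VY,RST}.

\begin{lemma}\label{lem:dictionary}
Let $N$ be a signing of the biadjacency matrix of $G$, and define a weighting $w$ of $D(G,M)$ by $N_{ij}/N_{ii}=-(-1)^{w(ij)}$. Then $N$ is Pfaffian if and only if $w$ is odd. In particular, $G$ is Pfaffian if and only if $D(G,M)$ is noneven.
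\end{lemma}

\begin{proof}
Divide each row by its diagonal entry. The nonzero terms of the determinant correspond to families of disjoint directed cycles, and the empty family contributes $1$. A cycle $C$ of length $\ell$ contributes the factor $(-1)^{\ell-1}(-1)^{\ell}(-1)^{w(C)}=-(-1)^{w(C)}$. Hence all terms are positive exactly when $w$ is odd.
\end{proof}

A digraph has no even directed cycle exactly when the constant weighting $1$ is odd. Every directed cycle lies in a strong component, and strong components can be computed in $\FNL$. We may therefore treat them separately.

\subsection{A basis of directed cycles}

Let $D$ be strongly connected, and fix a vertex $r$. For each $v\ne r$, choose the least arc entering $v$ that ends a shortest path from $r$ to $v$. These arcs form an out-branching $T$. Similarly, for each $u\neq r$, choose the least arc leaving $u$ that starts a shortest path from $u$ to $r$. These arcs form an in-branching $T'$. Let $d(u)$ be the distance from $u$ to $r$.

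For an arc $a=uv$ not in $T$, follow $T'$ from $v$ until it first meets the path of $T$ from $r$ to $u$. Call the meeting vertex $z(a)$. Let $C_a$ be the directed cycle consisting of $a$, the path of $T'$ from $v$ to $z(a)$, and the path of $T$ from $z(a)$ to $u$. All these objects can be computed in $\FNL$. The next lemma is a space efficient form of the reduction of Vazirani and Yannakakis~\cite{VY}.

\begin{lemma}\label{lem:basis}
Let $D$ be strongly connected.
\begin{enumerate}
\item If $D$ is noneven, then a weighting $w$ is odd if and only if $w(C_a)=1$ for all $a\notin T$.
\item A weighting with $w(C_a)=1$ for all $a\notin T$ can be computed in $\FNL$.
\end{enumerate}
\end{lemma}

\begin{proof}
Order the arcs outside $T$ as follows: first those of $T'$, by increasing value of $d$ at the tail, and then all others. Every arc of $C_a$ outside $T\cup\{a\}$ precedes $a$. Thus the cycles $C_a$ are linearly independent over $\F_2$. Their number is the dimension of the cycle space of the underlying multigraph, so they form a basis. A weighting that agrees with an odd weighting on this basis agrees with it on every directed cycle. This proves the first claim.

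For the second, put $\varphi(r)=0$. For $u\ne r$, let $a=uv$ be the arc of $T'$ leaving $u$, and put
\[
\varphi(u)=\begin{cases}\varphi(v),&\text{if }a\in T,\\ 1+\varphi(z(a)),&\text{if }a\notin T.\end{cases}
\]
Each value refers to a single vertex with smaller $d$. So $\varphi(u)$ is computed by following pointers while storing one bit. Set $w(a)=0$ for $a\in T$, and
\[
w(a)=1+\varphi(v)+\varphi(z(a))\qquad\text{for }a=uv\notin T.
\]
Every arc $xy$ of $T'$ then has weight $\varphi(x)+\varphi(y)$. Hence, for $a=uv\notin T$, the path of $T'$ in $C_a$ has weight $\varphi(v)+\varphi(z(a))$, and $w(C_a)=1$.
\end{proof}

\section{Reduction to braces}
\label{sec:reduction}

In this section, we reduce the recognition of noneven digraphs to the strongly $2$-connected case, in three rounds. A digraph is \emph{strongly $2$-connected} if it has at least three vertices and is strongly connected after deleting any one of them.

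\subsection{Torsos and cut vertices}

For $W\subseteq V(D)$, the \emph{torso} $D\tor W$ has vertex set $W$. It has an arc $xy$, where $x\ne y$, whenever $D$ has a directed path from $x$ to $y$ with no internal vertex in $W$. Torsos can be computed in $\FNL$, and a torso of a strongly connected digraph is strongly connected. We use two immediate properties.
\begin{itemize}
\item[(T1)] For $x,y,z\in W$, the vertex $y$ is reachable from $x$ in $D-z$ if and only if it is reachable from $x$ in $D\tor W-z$.
\item[(T2)] If $W'\subseteq W$, then $D\tor W\tor{W'}=D\tor{W'}$.
\end{itemize}
The next lemma is the digraph form of the tight cut reduction~\cite{VY,LR}.

\begin{lemma}\label{lem:split}
Let $D$ be strongly connected. Suppose that $V(D)=P\cup Q$, that $P\cap Q=\{v\}$, and that no arc goes from $Q-v$ to $P-v$. Then $D$ is noneven if and only if $D\tor P$ and $D\tor Q$ are noneven.
\end{lemma}

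\begin{proof}
An arc of $D\tor P$ that is not an arc of $D$ ends at $v$, and an arc of $D\tor Q$ that is not an arc of $D$ starts at $v$. So a directed cycle of either torso uses at most one such arc. Choose a realizing path in $D$ for each such arc. Every directed cycle of a torso then lifts to a directed cycle of $D$. Giving each such arc the weight of its path turns an odd weighting of $D$ into odd weightings of the torsos.

Conversely, let $w_P$ and $w_Q$ be odd weightings of the torsos. Use them on the arcs of $D$ inside $P$ and inside $Q$, respectively. Each remaining arc $xy$ has $x\in P-v$ and $y\in Q-v$. By strong connectivity, $xv$ is an arc of $D\tor P$ and $vy$ is an arc of $D\tor Q$. Put $w(xy)=w_P(xv)+w_Q(vy)+1$.

A directed cycle using none of these remaining arcs lies in $P$ or in $Q$, and has weight $1$. Any other directed cycle returns from $Q$ to $P$ through $v$, so it uses exactly one of them, say $xy$. Replacing $xy$ by $xv$ and $vy$ splits it into one directed cycle of each torso. Its weight is therefore $1+1+1=1$.
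\end{proof}

\subsection{Three rounds of decomposition}

Fix a root $r$ in a strongly connected digraph $D$. A vertex $x$ \emph{dominates} $y$ if every directed path from $r$ to $y$ contains $x$. Domination is the ancestor relation of a tree rooted at $r$, the \emph{dominator tree}~\cite{LT}. Let $W(v)$ consist of $v$ and its children in this tree. These sets can be computed in $\FNL$, since domination is a nonreachability condition. We say that $D$ is \emph{flat at $r$} if, for every $x\ne r$, all vertices of $D-x$ are reachable from $r$ in $D-x$. Equivalently, the dominator tree is a star centred at $r$.

\begin{lemma}\label{lem:dominators}
The digraph $D$ is noneven if and only if $D\tor{W(v)}$ is noneven for every vertex $v$. Moreover, $D\tor{W(v)}$ is flat at $v$.
\end{lemma}

\begin{proof}
We use induction on $|V(D)|$. If $D$ is flat at $r$, then $W(r)=V(D)$ and all other sets $W(v)$ are singletons, so there is nothing to prove.

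Otherwise, some $v\ne r$ dominates another vertex. Let $P$ be the set of vertices dominated by $v$, including $v$, and let $Q=(V(D)\setminus P)\cup\{v\}$. No arc goes from $Q-v$ to $P-v$, so Lemma~\ref{lem:split} applies. Root $D\tor Q$ at $r$ and $D\tor P$ at $v$.

By (T1), domination in $D\tor Q$ is the restriction of domination in $D$. The same holds in $D\tor P$. Indeed, every path from $r$ to a vertex of $P$ contains $v$, and every path from $r$ to $v$ avoids $P-v$. Thus the dominator trees of the two torsos are obtained by splitting that of $D$ at $v$. Both torsos are smaller than $D$, and the lemma follows by induction and (T2).
\end{proof}

Dominators in a digraph and in its reverse are a standard tool for locating cut vertices~\cite{ILS}. We show that one application in each direction leaves only the root to be dealt with.

\begin{proposition}\label{prop:pieces}
Given a strongly connected digraph $D$, one can compute in $\FNL$ a list of strongly $2$-connected digraphs such that $D$ is noneven if and only if all of them are noneven.
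\end{proposition}

\begin{proof}
The list is produced in three rounds.

\emph{Round 1.} Apply Lemma~\ref{lem:dominators}. This gives digraphs $H$, each flat at a root $v$.

\emph{Round 2.} Reversing all arcs preserves being noneven. Apply Lemma~\ref{lem:dominators} to the reverse of each $H$, with root $v$, and reverse the results. This gives torsos $J$ of $H$, each with a root $s$, such that the reverse of $J$ is flat at $s$.

We claim that $J$ itself is also flat at $s$. If $s=v$, this follows from (T1). Suppose that $s\ne v$, and let $x\in V(J)-s$. By construction, every path of $H$ from $x$ to $v$ contains $s$. In particular $x\ne v$, and a path from $s$ to $v$ cannot contain $x$. Since $H$ is flat at $v$, every vertex of $H-x$ is reachable from $v$, and hence from $s$, in $H-x$. The claim follows from (T1).

\emph{Round 3.} Replace each $J$ by the torsos $J\tor{K\cup\{s\}}$, where $K$ ranges over the vertex sets of the strong components of $J-s$. Then $J$ is noneven if and only if all these torsos are. To see this, choose a component $K$ that no arc of $J-s$ leaves, and apply Lemma~\ref{lem:split} with $Q=K\cup\{s\}$ and $P=V(J)\setminus K$. All new arcs of $J\tor P$ end at $s$, so $J\tor P-s$ has exactly the remaining strong components. We conclude by induction and (T2).

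Deleting $s$ from $J\tor{K\cup\{s\}}$ leaves a strongly connected digraph. After deleting any other vertex, every remaining vertex can reach $s$ and be reached from $s$, by flatness in both directions and (T1). So this torso is strongly $2$-connected, unless it has only two vertices. In that case it is noneven, and we omit it.

Each digraph in the list is indexed by three vertices of $D$, and the construction is a composition of three $\FNL$ functions.
\end{proof}

\section{Recognizing Pfaffian braces}
\label{sec:braces}

In this section, we recognize Pfaffian braces in deterministic logarithmic space.

Let $G$ be bipartite with colour classes $A$ and $B$ of size $n\ge3$. We write $N(S)$ for the set of vertices outside $S$ that have a neighbour in $S$. A \emph{square} is a set of four vertices, two in $A$ and two in $B$. We call $G$ a \emph{brace} if
\begin{equation}\label{eq:hall}
|N(S)|\ge |S|+2\qquad\text{for every }S\subseteq A\text{ with }1\le|S|\le n-2.
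\end{equation}
By Hall's theorem, this holds if and only if $G-X$ has a perfect matching for every square $X$. In particular, the condition is symmetric in $A$ and $B$. It is the usual definition of a brace, restricted to graphs with at least six vertices.

If $D(G,M)$ is strongly $2$-connected, then $G$ is a brace. Indeed, a set violating \eqref{eq:hall} gives a nonempty set of at most $n-2$ vertices of the digraph with at most one out-neighbour outside itself.

For a square $X$, let $C_X$ be the $4$-cycle on $X$ that alternates between $A$ and $B$. Its edges need not belong to $G$. The square $X$ is a \emph{trisector} if $G-X$ has at least three components.

The structure theorem of~\cite{RST,McCuaig} states that a brace is Pfaffian if and only if it is the Heawood graph or is obtained from planar braces by repeated trisums. A trisum glues three graphs along a common $4$-cycle, each graph having a vertex outside the cycle, and may then delete edges of the cycle. The vertices of that cycle form a trisector. We use only the following consequence.

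\begin{theorem}[\cite{RST,McCuaig}]\label{thm:rst}
A brace with no trisector is Pfaffian if and only if it is planar or is the Heawood graph.
\end{theorem}

\subsection{Separating squares}

The facts about trisectors in this subsection go back, in substance, to~\cite{RST}. We prove them in the form we need. Throughout, $X=\{a,a',b,b'\}$ is a square with $a,a'\in A$, and components are identified with their vertex sets.

\begin{lemma}\label{lem:components}
Let $G$ be a brace, and let $K$ be a component of $G-X$.
\begin{enumerate}
\item $G[K]$ has a perfect matching, and $N(K)=X$.
\item $G-Y$ is connected for every proper subset $Y$ of $X$.
\item $G[K\cup X]\cup C_X$ is a brace.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $G-X$ has a perfect matching, so does $G[K]$. Applying \eqref{eq:hall} to $K\cap A$ shows that $b,b'\in N(K)$, and symmetrically $a,a'\in N(K)$. This proves the first claim, which implies the second.

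Let $H=G[K\cup X]\cup C_X$, and let $S$ be a nonempty subset of $A\cap V(H)$ that omits at least two vertices of $A\cap V(H)$. If $S\cap X=\varnothing$, then $N_H(S)=N_G(S)$, and we are done. Otherwise $b,b'\in N_H(S)$. The set $S'=S\cup(A\setminus V(H))$ then satisfies
\[
N_G(S')\subseteq N_H(S)\cup(B\setminus V(H)).
\]
Since $|A\setminus V(H)|=|B\setminus V(H)|$, inequality \eqref{eq:hall} for $S'$ gives $|N_H(S)|\ge|S|+2$.
\end{proof}

\begin{lemma}\label{lem:k23}
A Pfaffian brace has no subgraph isomorphic to $K_{2,3}$.
\end{lemma}

\begin{proof}
Every $4$-cycle of a brace is conformal. In a Pfaffian signing, the product of the signs on such a cycle is therefore $-1$. The three $4$-cycles of $K_{2,3}$ cover each of its edges twice, so their three products cannot all be $-1$.
\end{proof}

\begin{lemma}\label{lem:sum}
Let $G$ be a brace containing $C_X$. Then $G$ is Pfaffian if and only if $G[K\cup X]$ is Pfaffian for every component $K$ of $G-X$.
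\end{lemma}

\begin{proof}
Each $G[K\cup X]$ is conformal, which gives the forward implication.

For the converse, let $M$ consist of $ab$, $a'b'$, and a perfect matching of each component. In $D(G,M)$, the edges $ab$ and $a'b'$ become vertices $p$ and $q$ joined in both directions. For each $K$, take an odd weighting of the subdigraph corresponding to $G[K\cup X]$. Adding $1$ to all arcs incident with $p$ preserves oddness, so we may assume that these weightings agree on $pq$. They then agree on $qp$ as well, and together define a weighting of $D(G,M)$.

A directed cycle that lies in none of the subdigraphs consists of a path from $p$ to $q$ in one of them and a path from $q$ to $p$ in another. Closing these paths with $qp$ and $pq$ gives two cycles of weight $1$. The two added arcs have total weight $1$. Hence the original cycle has weight $1$.
\end{proof}

\begin{lemma}\label{lem:add}
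If $X$ is a trisector of a Pfaffian brace $G$, then $G\cup C_X$ is a Pfaffian brace.
\end{lemma}

\begin{proof}
Adding an edge of $C_X$ preserves \eqref{eq:hall} and the components of $G-X$. So it suffices to add one missing edge, say $ab$. We show that every conformal cycle $Z$ of $G-a-b$ is conformal in $G$. A Pfaffian signing of $G$ then restricts to a Pfaffian signing of $G-a-b$. We can therefore choose the sign of $ab$ so that the perfect matchings containing it have the same sign as the others.

Let $M_1$ and $M_2$ be perfect matchings of $G-a-b$ with symmetric difference $Z$. Each component of $G-X$ has equally many vertices of both colours. So $M_i$ either contains $a'b'$, or matches $a'$ and $b'$ into a single component, which we say it \emph{uses}. If $Z$ contains $a'$ or $b'$, then every component meeting $Z$ is used by $M_1$ or $M_2$. Otherwise $Z$ lies in one component, and $M_1$ and $M_2$ use the same component, if any. In either case, some component $K$ is disjoint from $Z$ and is not used by $M_1$.

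Choose a neighbour $u\in K$ of $a$. A perfect matching of $G-\{a,a',u,b'\}$ must match $b$ into $K$, because $K-u$ has a surplus of one vertex of $A$. Together with $au$, this gives a perfect matching of $G[K\cup\{a,b\}]$. Substituting it for the edges of $M_1$ inside $K$ shows that $Z$ is conformal in $G$.
\end{proof}

A set $X$ \emph{separates} two vertices if they lie in different components of $G-X$. A trisector $X$ \emph{crosses} a trisector $Y$ if it separates two vertices of $Y$.

\begin{lemma}\label{lem:cross}
In a Pfaffian brace, no trisector crosses another.
\end{lemma}

\begin{proof}
Suppose that $X$ separates two vertices of $Y$. Each component $L$ of $G-Y$ is adjacent to both of these vertices, so it contains a vertex of $X$. As there are at least three such components,
\begin{equation}\label{eq:two}
|X\cap(L\cup Y)|\le2\qquad\text{for every component }L\text{ of }G-Y.
\end{equation}
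It also follows that $Y$ separates two vertices of $X$. By symmetry, each component of $G-X$ contains a vertex of $Y$. Hence some component $K$ of $G-X$ contains exactly one vertex $y$ of $Y$, and we may assume that $y\in A$.

Let $Q$ be a component of $G[K]-y$. It lies in a component $L$ of $G-Y$, so
\[
N(Q)\subseteq Z:=\{y\}\cup\bigl(X\cap(L\cup Y)\bigr).
\]
By \eqref{eq:two}, $|Z|\le3$. The set $Z$ separates $Q$ from the other components of $G-X$. By Lemma~\ref{lem:components}, it is therefore not a proper subset of a square, so it consists of three vertices of $A$. Thus $N(Q\cap A)\subseteq Q\cap B$. By \eqref{eq:hall}, either $|Q\cap B|\ge|Q\cap A|+2$, or $Q$ is a single vertex of $B$.

Since $K$ has a perfect matching, the differences $|Q\cap B|-|Q\cap A|$ sum to $1$ over all such $Q$. So $K$ consists of $y$ and one vertex of $B$. As $N(K)=X$, the vertex $y$ is adjacent to $b$ and $b'$. In $G\cup C_X$, the vertices $b$ and $b'$ now have the three common neighbours $a,a',y$. This contradicts Lemmas~\ref{lem:k23} and~\ref{lem:add}.
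\end{proof}

\subsection{Blocks}

Let $\cT$ be the set of all trisectors of a brace $G$, and put
\[
G^+=G\cup\bigcup_{X\in\cT}C_X .
\]
A vertex set is \emph{inseparable} if no member of $\cT$ separates two of its vertices. A \emph{block} is a maximal inseparable set with at least five vertices.

Blocks have short descriptions. If $Z$ is inseparable and $|Z|=5$, define
\[
W_Z=\{v: Z\cup\{v\}\text{ is inseparable}\}.
\]
For each $X\in\cT$, the set $Z\setminus X$ is nonempty, and $W_Z\setminus X$ lies in the component of $G-X$ containing it. So $W_Z$ is inseparable, and the blocks are exactly the sets $W_Z$. The following criterion involves no recursion.

\begin{proposition}\label{prop:blocks}
A brace $G$ is Pfaffian if and only if the following three conditions hold.
\begin{enumerate}
\item No trisector crosses another.
\item $G^+$ has no subgraph isomorphic to $K_{2,3}$.
\item For every block $W$, the graph $G^+[W]$ is planar or is the Heawood graph.
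\end{enumerate}
\end{proposition}

\begin{proof}
Under condition 1, for all $X,Y\in\cT$, the set $X\setminus Y$ lies in one component of $G-Y$. Adding any of the cycles $C_X$ therefore leaves the components of $G-Y$ unchanged. By Lemma~\ref{lem:add}, applied to one trisector at a time, $G$ is Pfaffian if and only if $G^+$ is. Lemmas~\ref{lem:cross} and~\ref{lem:k23} now show that conditions 1 and 2 are necessary. We assume them for the rest of the proof.

Call $W\subseteq V(G)$ a \emph{part} if $G^+[W]$ is a brace and $N_{G^+}(L)\in\cT$ for every component $L$ of $G^+-W$. The set $V(G)$ is a part. We make two observations about a part $W$.

\medskip
\noindent\emph{(a) If $Y\in\cT$ separates two vertices of $W$, then $Y\subseteq W$.}

Otherwise $Y$ meets a component $L$ of $G^+-W$. Let $X=N_{G^+}(L)$. Then $L$ is a component of $G^+-X$, and condition 1 gives $Y\subseteq L\cup X$. So $Y\cap W$ is a proper subset of $X$. By Lemma~\ref{lem:components}, deleting it from $G^+[W]$ leaves a connected graph, a contradiction.

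\medskip
\noindent\emph{(b) Let $Y\subseteq W$ be a square such that $G^+[W]\cup C_Y$ contains no $K_{2,3}$. Then distinct components of $G^+[W]-Y$ lie in distinct components of $G^+-Y$.}

Consider a path of $G^+-Y$ that leaves $W$ through a component $L$ of $G^+-W$. It leaves and returns at vertices of $C_X-Y$, where $X=N_{G^+}(L)$. The graph $C_X-Y$ is connected unless $X\cap Y$ is a pair of vertices of the same colour. Such a pair would have four common neighbours in $C_X\cup C_Y$, which is excluded. So the path can be rerouted inside $W$, and (b) follows.

\medskip
We now decompose $V(G)$; this process is used only in the proof. Suppose that some $Y\in\cT$ separates two vertices of a part $W$. By (a), $Y\subseteq W$, and by condition 2, (b) applies to $Y$. Replace $W$ by the sets $K\cup Y$, where $K$ ranges over the components of $G^+[W]-Y$.

Each $K\cup Y$ is a smaller part. Indeed, it induces a brace by Lemma~\ref{lem:components}. By (b), every component of $G^+-(K\cup Y)$ is either a component of $G^+-Y$, with neighbourhood $Y$, or a component of $G^+-W$. Also by (b), every inseparable subset of $W$ lies in one of the new parts. By Lemma~\ref{lem:sum}, $G^+[W]$ is Pfaffian if and only if all the new parts induce Pfaffian graphs.

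Continue until all parts are inseparable. Each final part has at least six vertices, two final parts share at most four vertices, and every inseparable set lies in a final part. Hence the final parts are exactly the blocks. We have shown that $G$ is Pfaffian if and only if $G^+[W]$ is Pfaffian for every block $W$. Planar graphs and the Heawood graph are Pfaffian, so the three conditions are sufficient.

Finally, suppose that $G$ is Pfaffian, and let $W$ be a block. We claim that the Pfaffian brace $G^+[W]$ has no trisector. If $Y$ were one, then $G^+[W]\cup C_Y$ would contain no $K_{2,3}$, by Lemmas~\ref{lem:add} and~\ref{lem:k23}. By (b), the set $W$ would meet at least three components of $G^+-Y$, and hence of $G-Y$. So $Y$ would belong to $\cT$ and separate two vertices of $W$, which is impossible. Theorem~\ref{thm:rst} now gives condition 3.
\end{proof}

\begin{corollary}\label{cor:braces}
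Whether a given brace is Pfaffian can be decided in deterministic logarithmic space.
\end{corollary}

\begin{proof}
Undirected connectivity is in logarithmic space~\cite{Reingold}, and hence so is planarity~\cite{AM}. Membership in $\cT$, adjacency in $G^+$, and membership in $W_Z$ are decided by trying all tuples of a bounded number of vertices and making connectivity queries. The three conditions of Proposition~\ref{prop:blocks} can be checked in the same way, with one planarity test for each set $W_Z$.
\end{proof}

\section{Parallel Pfaffian recognition}
\label{sec:parallel}

In this section, we combine the preceding results and extend them to nonbipartite graphs.

\subsection{Even cycles and bipartite graphs}

\begin{proof}[Proof of Theorems~\ref{thm:even} and~\ref{thm:bipartite}]
Given a digraph $D$, apply Proposition~\ref{prop:pieces} to each strong component. Each resulting digraph corresponds to a brace, which we test by Corollary~\ref{cor:braces}. By Lemma~\ref{lem:dictionary}, this decides in $\NL$ whether $D$ is noneven.

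To test whether a weighting $w$ is odd, check that $D$ is noneven and that $w(C_a)=1$ for all basis cycles of all strong components. This is correct by Lemma~\ref{lem:basis}. If $D$ is noneven, the same lemma constructs an odd weighting in $\FNL$; arcs between strong components may be weighted arbitrarily. Taking $w$ to be the constant $1$ puts the even cycle problem in $\NL$. Lemma~\ref{lem:dictionary} gives the upper bounds for a bipartite graph with a given perfect matching. If no matching is given, we first find one by~\cite{CGGRT}, and accept if none exists. Since $\NL\subseteq\NC$, P\'olya's problem is in $\NC$.

For hardness, we reduce from reachability between distinct vertices $s$ and $t$ in an acyclic digraph $R$, which is $\NL$-complete. Subdivide each arc of $R$ once, and add a path of length two from $t$ to $s$. The result has an even directed cycle if and only if $s$ reaches $t$. So the even cycle problem is $\NL$-hard, and by Lemma~\ref{lem:dictionary} so is testing an orientation.

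Next, take the complete digraph on three vertices, whose bipartite graph is $K_{3,3}$. Replace one arc $xy$ by a copy of $R$ together with the arcs $xs$ and $ty$. If $s$ reaches $t$, the result contains a subdivision of the complete digraph. It then has no odd weighting, because the three cycles of length two cover the same arcs as the two cycles of length three. If $s$ does not reach $t$, all directed cycles lie in the complete digraph minus one arc. That digraph is noneven, since $K_{3,3}$ minus an edge is planar. Thus recognition is $\NL$-hard as well.
\end{proof}

\subsection{Nonbipartite graphs}

The \emph{bipartite double cover} $\widetilde H$ of a graph $H$ is the bipartite graph whose biadjacency matrix is the adjacency matrix of $H$. The skew-adjacency matrix of an orientation of $H$ is a signing of $\widetilde H$. The perfect matchings of $\widetilde H$ are the permutations of $V(H)$ that move each vertex to a neighbour.

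\begin{lemma}\label{lem:cover}
Let $S$ be the skew-adjacency matrix of an orientation of a graph $H$ with a perfect matching. If $S$ is a Pfaffian signing of $\widetilde H$, then the orientation is Pfaffian. The converse holds if $H$ has no odd cover.
\end{lemma}

\begin{proof}
In a term of $\det S$, a transposition contributes the factor $1$. An even cycle of length at least four contributes $1$ if it is oddly oriented, and $-1$ otherwise. A perfect matching of $H$ gives a positive term. A conformal even cycle, together with a perfect matching of the remaining vertices, also gives a term. So if all terms have the same sign, then every conformal even cycle is oddly oriented.

Now suppose that $H$ has no odd cover. Every contributing permutation then has only even cycles, since otherwise splitting its even cycles into edges would give an odd cover. Each of its cycles of length at least four is therefore conformal. If the orientation is Pfaffian, all terms are positive.
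\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonbipartite}]
Encode an orientation of $G$ by a vector $\rho\in\F_2^{E(G)}$. We process all sets $X$ of at most $k$ vertices in parallel. For a given $X$, consider all matchings $F$ that cover $X$ and in which every edge meets $X$. There are polynomially many, and every perfect matching of $G$ contains exactly one of them. Put $H_F=G-V(F)$, and proceed as follows.
\begin{enumerate}
\item For each $F$, find a perfect matching of $\widetilde H_F$ by~\cite{CGGRT}. If there is none, then $H_F$ has no perfect matching, and we discard $F$. If the permutation found has an odd cycle, abandon $X$. Otherwise, take alternate edges of its cycles to obtain a perfect matching $M_F$ of $H_F$.

\item For each remaining $F$, test whether $\widetilde H_F$ is Pfaffian, using Theorem~\ref{thm:bipartite}. If one of them is not, abandon $X$.

\item Form a system of equations in $\rho$ expressing two requirements: the skew-adjacency matrix of each remaining $H_F$ is a Pfaffian signing of $\widetilde H_F$, and all the perfect matchings $F\cup M_F$ have the same sign.
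\end{enumerate}

The system in Step 3 is linear over $\F_2$ and has polynomial size. For the first requirement, the weighting in Lemma~\ref{lem:dictionary} is an affine function of $\rho$, and Lemma~\ref{lem:basis} gives one equation per basis cycle. For the second, reversing an edge changes the signs of exactly those perfect matchings that contain it.

Every solution is a Pfaffian orientation of $G$. Indeed, by Lemma~\ref{lem:cover}, every perfect matching of $G$ containing $F$ has the sign of $F\cup M_F$, and these signs agree.

Conversely, let $X$ witness that $G\in\cG_k$, and let $\rho$ be a Pfaffian orientation. No $H_F$ has an odd cover, since adding $F$ would give an odd cover of $G$ whose odd cycles avoid $X$. So $X$ is not abandoned in Step 1. The restriction of $\rho$ to each remaining $H_F$ is Pfaffian, because $H_F$ is conformal. By Lemma~\ref{lem:cover}, $X$ is not abandoned in Step 2, and $\rho$ satisfies the system.

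Thus the Pfaffian orientations of $G$ are exactly the vectors that solve the system of some set $X$ that was not abandoned. Linear systems over $\F_2$ can be solved in $\NC$~\cite{Mulmuley}. This gives recognition, construction, and the test for a given orientation. Finally, for a Pfaffian orientation, the number of perfect matchings is the absolute value of the Pfaffian, which can be computed in $\NC$~\cite{MSV}.
\end{proof}

Pant and Singh proved that an orientation of a matching covered graph is non-Pfaffian exactly when reversing the edges of some cut makes it strongly connected~\cite[Theorem~1.2]{PS}. This gives one more consequence.

\begin{corollary}
Fix $k$. Given an orientation of a matching covered graph in $\cG_k$, one can decide in $\NC$ whether reversing some cut makes it strongly connected.
\end{corollary}

\section{Open questions}

The main question not answered here is whether a general graph, given with a perfect matching, can be tested for being Pfaffian in $\NC$, or even in $\NL$. Without the matching, an $\NC$ algorithm would also decide the existence of perfect matchings in general graphs in $\NC$. Our method does not appear to extend directly, since it depends on a structure theorem for braces that has no counterpart for bricks. A second question concerns search. When a digraph is noneven, Lemma~\ref{lem:basis} finds an even directed cycle in $\FNL$ if one exists. Otherwise our algorithm proves that such a cycle exists, but does not exhibit it. It would be interesting to find one in $\NC$ in all cases.

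\end{document}
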